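\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\n}{\mathbf{n}}
\newcommand{\e}{\mathbf{e}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\rot}{\mathsf{R}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\diam}{diam}

\title[Stable chiral skyrmions of every degree]{Stable chiral skyrmions of every degree and every nesting pattern}
\author{Claude}
\date{Autonomous unpublished manuscript}

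\begin{document}

\begin{abstract}
We consider the planar Landau--Lifshitz energy with Dzyaloshinskii--Moriya interaction and easy-axis anisotropy. We prove that every finite rooted tree is the nesting pattern of the domain walls of a smooth local minimizer, provided that the coupling is close enough to the helical threshold and the applied field is weak. These solutions are the skyrmion bags known from simulations and experiments. In particular, every integer is the degree of a stable skyrmion, and the number of non-axisymmetric stable skyrmions of any given degree diverges at the threshold. We also show that, for each fixed coupling just below the threshold, critical points exist in all degrees simultaneously.
\end{abstract}

\maketitle

\section{Introduction}

We are concerned with the micromagnetic energy
\begin{equation}\label{eq:E}
E_{r,h}[\n]=D[\n]+rH[\n]+A[\n]+hZ[\n],\qquad r>0,\quad h\ge0,
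\end{equation}
whose four terms are
\begin{align*}
D[\n]&=\frac12\int_{\R^2}|\nabla\n|^2dx, & H[\n]&=\int_{\R^2}(\n-\e_3)\cdot(\nabla\times\n)\,dx,\\
A[\n]&=\frac12\int_{\R^2}(1-n_3^2)\,dx, & Z[\n]&=\int_{\R^2}(1-n_3)\,dx.
\end{align*}
The curl is taken with $\partial_3=0$. The energy is defined on
\[
\M=\{\n:\R^2\to\Sp^2\mid \n-\e_3\in H^1(\R^2;\R^3)\},
\]
and local minimality always refers to the $H^1$ distance. Each $\n\in\M$ has a degree
\[
Q[\n]=\frac1{4\pi}\int_{\R^2}\n\cdot\partial_1\n\times\partial_2\n\,dx\in\Z .
\]

\medskip

The functional \eqref{eq:E} describes a thin ferromagnetic film without inversion symmetry. Its terms represent exchange, the Dzyaloshinskii--Moriya interaction, easy-axis anisotropy and a perpendicular field. At $h=0$ a straight wall between the states $\pm\e_3$ costs $2-\pi r$ per unit length, and the homogeneous state gives way to a helix when this cost becomes negative \cite{RT,MS}. We therefore set
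\[
r_c=\frac2\pi,\qquad \delta=1-\frac r{r_c}.
\]

The basic skyrmion, which has degree $-1$, is now well understood. It was constructed as a minimizer by Melcher \cite{Mel} for the Zeeman potential, and by Bernand-Mantel--Muratov--Simon \cite{BMS} for the anisotropy potential. Li--Melcher \cite{LM} proved stability of the axisymmetric solution in strong fields. Very recently, Di Fratta--Muratov--Simon--Slastikov \cite{DMSS} showed that for $h=0$ and every $r<r_c$ the minimizer of this degree is axisymmetric and unique up to translation. See also \cite{Duan,Li}.

Simulations suggest a much richer picture. Bogdanov--Hubert \cite{BH} found solutions with several concentric walls. Rybakov--Kiselev \cite{RK} and Foster et al.\ \cite{Fos} found stable solutions of arbitrary degree, in which one closed wall encloses many others. These are called \emph{skyrmion bags}, and they have been observed in liquid crystals and in magnets \cite{Fos,Tang}.

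The closest rigorous result is due to Muratov--Simon--Slastikov \cite{MSS}, who obtained minimizers of higher degree on bounded domains, where a Dirichlet condition confines the skyrmions. In the plane, existence in higher degree is left open in \cite{DMSS}, which also reports numerical evidence for many non-radial local minimizers of degree $-1$. We know of no proof in the literature that \eqref{eq:E} has a local minimizer of degree $k\le-2$, a nonconstant one of degree $0$, or a non-axisymmetric one of degree $-1$. We construct all of these.

\medskip

Our starting point is the work of Ibrahim--Miura--Rom\'an--Shimizu \cite{IMRS} on the potential $Z-A$. Following \cite{DM,BRS}, they use the factorization
\begin{equation}\label{eq:IMRS}
D+rH+Z-A=4\pi r^2Q+\frac{r^2}2\int_{\R^2}|\cD^r_1\n+\n\times\cD^r_2\n|^2dx+(1-r^2)D,
\end{equation}
where $\cD_j^r=\partial_j-\frac1r\e_j\times\cdot\,$. It splits the energy into a Bogomol'nyi functional and a coercive term whose coefficient vanishes at the threshold. From this they compute the infimum in every degree, and show that for $r<1$ it is attained only in degrees $0$ and $-1$.

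We apply the same mechanism to local minimizers. For \eqref{eq:E} it takes the form
\begin{equation}\label{eq:fact}
E_{r,h}=(1-\delta)W+\delta(D+A)+hZ,\qquad \frac14\|\cD\n\|_{L^2}^2\le W[\n]\le\frac34\|\cD\n\|_{L^2}^2,
\end{equation}
where $\cD\n=0$ is the first-order equation of a straight wall. The square in \eqref{eq:IMRS} controls only half of the gradient, and the appendix of \cite{IMRS} exhibits families of minimizers along which $\{n_3=0\}$ changes its topology. In contrast, $W$ controls the entire deviation from a straight wall. Consequently walls cannot break, merge or disappear at low energy, although large closed walls are almost free. Their arrangement becomes an invariant, much finer than the degree.

\medskip

To describe this invariant, let $\F$ be the set of $f\in C^\infty(\R^2)$ such that $\liminf_{|x|\to\infty}f>0$ and $\nabla f\ne0$ on $\{f=0\}$. The zero set of $f\in\F$ consists of finitely many disjoint Jordan curves. We regard each curve as a descendant of the curves surrounding it. This defines, up to isomorphism, a rooted forest $\T(f)$, the \emph{nesting pattern} of $f$. For a rooted forest $T$ we write $|T|$ for the number of vertices, $d(v)$ for the number of ancestors of a vertex $v$, and
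\[
\hgt(T)=1+\max_{v\in T}d(v),\qquad q(T)=-\sum_{v\in T}(-1)^{d(v)}.
\]
The basic skyrmion corresponds to a single vertex. Our first result realizes all other trees.

\begin{theorem}\label{thm:tree}
There are absolute constants $c_0,\eta>0$ with the following property. Let $T$ be a finite rooted tree, and let
\begin{equation}\label{eq:range}
0<\delta\le\frac{c_0}{|T|^2\hgt(T)},\qquad 0\le h\le\frac{c_0}{|T|^4}.
\end{equation}
Then $E_{r,h}$ has a smooth local minimizer $\n=\n^T\in\M$ such that
\[
n_3\in\F,\qquad \T(n_3)=T,\qquad Q[\n]=q(T),\qquad E_{r,h}[\n]\le\frac\eta2.
\]
Every continuous path in $\M$ from $\n^T$ to $\e_3$, or to $\n^{T'}$ with $T'\ne T$, contains a map of energy at least $\eta$.
\end{theorem}

For instance, the path with two vertices gives a nonconstant local minimizer of degree $0$. A root with two children, each of which has one child, gives a non-axisymmetric local minimizer of degree $-1$. In general we obtain the following.

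\begin{corollary}\label{cor:degree}
There are absolute constants $c_1,\delta_1>0$ such that, for $h=0$ and $0<\delta\le\delta_1$, the following hold.
\begin{enumerate}
\item[(i)] Every integer $k$ with $|k|\le c_1\delta^{-1/2}$ is the degree of a nonconstant local minimizer.
\item[(ii)] Every integer $k$ with $|k|\le c_1\delta^{-1/3}$ is the degree of at least $\exp(c_1\delta^{-1/3})$ local minimizers. Their nesting patterns are pairwise different, and none of them is axisymmetric.
\end{enumerate}
\end{corollary}

In these statements the admissible couplings depend on the degree. Our second result removes this dependence for critical points.

\begin{theorem}\label{thm:all}
There is an absolute constant $\delta_0>0$ such that, for $h=0$ and $0<\delta\le\delta_0$, the energy has a smooth nonconstant critical point in $\M$ of degree $k$ for every $k\in\Z$. It is a local minimizer in $\M$ if $|k|\le c_1\delta^{-1/2}$, and a local minimizer among maps with a discrete rotational symmetry otherwise.
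\end{theorem}

\begin{remark}[Origin of the tools]
The null Lagrangians behind \eqref{eq:fact} belong to the class used in \cite{DMSS}, where it is also shown that the infimum in degree $-1$ is zero at $r=r_c$. We claim no novelty for calibrating the threshold energy, but we prove \eqref{eq:fact} in full because we need the two-sided bound. Defining topological invariants by mollification goes back to \cite{SU,BN}. Minimization in topological sectors of a sublevel set was used for the Ginzburg--Landau energy in \cite{RS,Alm}, where the sectors come from the topology of the domain. The picture of closed walls as elastic curves appears in \cite{RT,Kuc}. The new ingredient is the identification of the nesting pattern as an invariant of low-energy maps.
\end{remark}

\begin{remark}[Scope]
We do not compute the constants, and we do not claim uniqueness for a given tree. We also do not prove that \emph{local minimizers} of all degrees coexist at one fixed coupling. For large $|k|$, the solutions in Theorem \ref{thm:all} may be unstable under perturbations that break the symmetry.
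\end{remark}

Section \ref{sec:prelim} collects notation and elementary facts, and Section \ref{sec:fact} establishes \eqref{eq:fact}. Theorem \ref{thm:tree} and Corollary \ref{cor:degree} are proved in Section \ref{sec:local}, and Theorem \ref{thm:all} in Section \ref{sec:all}.

\section{Preliminaries}\label{sec:prelim}

From now on $0<\delta\le\frac12$ and $0\le h\le1$, and we abbreviate $E=E_{r,h}$. The letter $C$ denotes absolute constants. We write $B_s(x)$ for an open disc, and $B_s=B_s(0)$.

\subsection{Properties of the functionals}

For $\n\in\M$ we put $u=(n_2,-n_1)$. Then $|u|^2=1-n_3^2$ and
\begin{equation}\label{eq:curl}
(\nabla\times\n)_3=\dv u,\qquad \n\cdot(\nabla\times\n)=n_3\dv u-u\cdot\nabla n_3.
\end{equation}
Integrating by parts, we get $H[\n]=-2\int u\cdot\nabla n_3\,dx$.

All terms of $E$ are continuous on $\M$. Maps with $\n-\e_3\in C_c^\infty$ are dense in $\M$: one mollifies, cuts off near infinity and projects to the sphere, as in \cite{SU,Mel}.

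The variations $(\n+t\xi)/|\n+t\xi|$ with $\xi\in C_c^\infty$ lead to the Euler--Lagrange equation
\begin{equation}\label{eq:EL}
-\Delta\n=|\nabla\n|^2\n+P_{\n}\big((n_3+h)\e_3-2r\nabla\times\n\big),
\end{equation}
where $P_\n$ is the orthogonal projection onto $\n^\perp$.

For $j=1,2$ we define
\[
\Xi_j(\n)=\frac{u_j}{|u|}(\e_3-n_3\n),\qquad \Xi_j(\pm\e_3)=0,\qquad \cD_j\n=\partial_j\n-\Xi_j(\n).
\]
The map $\Xi$ is Lipschitz on $\Sp^2$, and $|\Xi|=|u|\le1$. Hence
\begin{equation}\label{eq:small}
\|\nabla\n\|_{L^2(B_s(x))}\le\|\cD\n\|_{L^2(B_s(x))}+\sqrt\pi\,s .
\end{equation}
Taking third components, we also have
\begin{equation}\label{eq:third}
\nabla n_3=|u|u+(\cD\n)_3 .
\end{equation}

If $\n$ is $C^1$, then near a point where $u\ne0$ we may write
\[
n_3=\cos\theta,\qquad u=s\nu,\qquad s=\sin\theta,\qquad \nu=(\cos\varphi,\sin\varphi).
\]
Set $a=-\nabla\theta$, $b=s\nabla\varphi$ and $a\wedge b=a_1b_2-a_2b_1$. Since $\e_3-n_3\n=-s\,\partial_\theta\n$, we obtain
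\begin{equation}\label{eq:coord}
\begin{aligned}
|\nabla\n|^2&=|a|^2+|b|^2, & \n\cdot\partial_1\n\times\partial_2\n&=-a\wedge b,\\
|\cD\n|^2&=|a-s\nu|^2+|b|^2, & \n\cdot\cD_1\n\times\cD_2\n&=-(a-s\nu)\wedge b,\\
\nabla n_3&=sa, & s\dv\nu&=\nu\wedge b.
\end{aligned}
\end{equation}

\subsection{Nesting patterns}

We need the following standard stability property.

\begin{lemma}\label{lem:isotopy}
\begin{enumerate}
\item[(i)] If $f_t=(1-t)f_0+tf_1\in\F$ for all $t\in[0,1]$, then $\T(f_0)=\T(f_1)$.
\item[(ii)] Let $f_j,f\in\F$ and $f_j\to f$ in $C^1_{\rm loc}$. If the zero sets of the $f_j$ lie in a common disc, then $\T(f_j)=\T(f)$ for large $j$.
\end{enumerate}
\end{lemma}

\begin{proof}
In (i), the set $\{(t,x)\mid f_t(x)=0\}$ is compact. Cut off the vector field $-(f_1-f_0)\nabla f_t/|\nabla f_t|^2$ outside a small neighborhood of this set. Its flow is an isotopy of the plane that carries $\{f_0=0\}$ to $\{f_1=0\}$, and so it preserves nesting.

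In (ii), all the functions are positive outside some closed disc. On this disc $|f|+|\nabla f|$ has a positive minimum. Thus (i) applies to $f$ and $f_j$ for large $j$.
\end{proof}

\section{Factorization and regularity}\label{sec:fact}

\subsection{The factorization}

For $|t|<1$ let
\[
F(t)=\int_0^t\big(1-2r_c\sqrt{1-\tau^2}\big)\,d\tau,\qquad \gamma(t)=\frac{F(t)}{1-t^2}.
\]
The value $r_c=2/\pi$ is exactly the one for which $F(\pm1)=0$. Therefore $\gamma$ extends to a continuous odd function on $[-1,1]$. We define
\[
w(\n)=\frac12|\cD\n|^2-\gamma(n_3)\,\n\cdot\cD_1\n\times\cD_2\n,\qquad W[\n]=\int_{\R^2}w(\n)\,dx .
\]

\begin{proposition}\label{prop:fact}
We have $|\gamma|\le\frac12$, and hence $\frac14|\cD\n|^2\le w(\n)\le\frac34|\cD\n|^2$. Moreover, $E_{r_c,0}=W$ on $\M$. In particular, \eqref{eq:fact} holds, and
\begin{equation}\label{eq:coercive}
\|\cD\n\|_{L^2}^2\le8E[\n],\qquad D[\n]+A[\n]\le\frac{E[\n]}\delta .
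\end{equation}
\end{proposition}

\begin{proof}
On $[0,1]$ the function $F$ is convex and vanishes at both endpoints, so $F\le0$. The function $F(t)+\frac12(1-t^2)$ vanishes at $t=1$. Its derivative $1-t-2r_c\sqrt{1-t^2}$ is nonpositive on $[0,1]$, because $2r_c>1$. Thus $-\frac12\le\gamma\le0$ on $[0,1]$, and $|\gamma|\le\frac12$ by oddness.

Both $E_{r_c,0}$ and $W$ are continuous on $\M$, so we may assume that $\n-\e_3\in C_c^\infty$. Let $\Psi(\n)=F(n_3)\nu$, extended by zero at the poles. This is a Lipschitz function on $\Sp^2$, since $|F'|\le1$ and $|F(n_3)|\le s^2/2$. Where $u\neq0$, the identities \eqref{eq:coord} give
\begin{align*}
w(\n)&=\tfrac12\big(|a|^2+|b|^2+s^2\big)-s\,\nu\cdot a+\gamma\,a\wedge b-\gamma s\,\nu\wedge b,\\
\dv\Psi(\n)&=(1-2r_cs)s\,\nu\cdot a+\gamma s\,\nu\wedge b,\\
\gamma\,\n\cdot\partial_1\n\times\partial_2\n&=-\gamma\,a\wedge b .
\end{align*}
Adding these three lines, we find
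\[
w(\n)+\dv\Psi(\n)+\gamma(n_3)\,\n\cdot\partial_1\n\times\partial_2\n=\frac12|\nabla\n|^2+\frac12|u|^2-2r_c\,u\cdot\nabla n_3 .
\]
Almost everywhere on $\{u=0\}$, every term of this identity vanishes.

We now integrate over $\R^2$. The divergence contributes zero. The Jacobian term contributes $Q[\n]\int_{\Sp^2}\gamma(y_3)\,d\mathcal H^2(y)$ by the degree formula, and this is zero because $\gamma$ is odd. Hence $W=E_{r_c,0}$. Since $r=(1-\delta)r_c$, we obtain \eqref{eq:fact}, and then \eqref{eq:coercive}.
\end{proof}

\subsection{Regularity}

We use the following result of Sharp--Topping \cite[Theorem 1.1]{ST}. Let $1<p<2$, and let $U\in H^1(B_1;\R^3)$ solve $-\Delta U=\Omega\cdot\nabla U+f$, where $f\in L^p$ and $\Omega\in L^2(B_1;\mathfrak{so}(3)\otimes\R^2)$. Then $U\in W^{2,p}_{\rm loc}$. If $\|\Omega\|_{L^2}$ is below a constant depending only on $p$, then
\[
\|U\|_{W^{2,p}(B_{1/2})}\le C_p\big(\|f\|_{L^p(B_1)}+\|U\|_{L^1(B_1)}\big).
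\]

\begin{lemma}\label{lem:reg}
Weak $H^1$ solutions of \eqref{eq:EL} are smooth. There are absolute constants $\eps_1,K>0$ such that every solution on $B_1(x)$ with $\|\cD\n\|_{L^2(B_1(x))}\le\eps_1$ satisfies
\begin{equation}\label{eq:reg}
\|\nabla\n\|_{C^{0,1/3}(B_{1/2}(x))}\le K .
\end{equation}
\end{lemma}

\begin{proof}
Equation \eqref{eq:EL} has the above form, with $\Omega_{ij}=n_i\nabla n_j-n_j\nabla n_i$ and $|f|\le C(1+|\nabla\n|)$. Taking $p=3/2$, we get $\nabla\n\in L^6_{\rm loc}$. Then $\Delta\n\in L^3_{\rm loc}$, so $\n\in W^{2,3}_{\rm loc}\subset C^{1,1/3}_{\rm loc}$. Schauder theory yields smoothness.

If $\eps_1$ is small, \eqref{eq:small} gives the required smallness of $\Omega$ on all discs of a small absolute radius inside $B_1(x)$. All the preceding estimates then hold with absolute constants.
\end{proof}

\section{Local minimizers}\label{sec:local}

The proof of Theorem \ref{thm:tree} has three parts. We construct maps of small energy with prescribed walls, attach a pattern to every map of small energy, and minimize among maps with a given pattern.

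\subsection{Circular walls}

\begin{lemma}\label{lem:test}
Let $\rho\ge2$. Let $\Gamma_v$ be finitely many circles with radii $R_v\ge2\rho$, whose open $\rho$-neighborhoods are pairwise disjoint. Then there is a smooth $\n\in\M$, equal to $\pm\e_3$ outside these neighborhoods, such that $\{n_3=0\}=\bigcup_v\Gamma_v$ and
\begin{gather}
|\nabla\n|+|\nabla^2\n|\le C,\qquad |\cD\n|\le\frac C\rho,\label{eq:test1}\\
E_{r,0}[\n]\le C\sum_v\Big(\frac1{R_v}+R_ve^{-2\rho}+\delta R_v\Big).\label{eq:test2}
\end{gather}
\end{lemma}

\begin{proof}
The function $\Theta(\sigma)=2\arctan e^{-\sigma}$ solves $\Theta'=-\sin\Theta$. Let $\zeta:\R\to[0,1]$ be a smooth cut-off function, equal to $1$ for $|\sigma|\le\rho-1$ and to $0$ for $|\sigma|\ge\rho-\frac12$, with $|\zeta'|+|\zeta''|\le C$. Set $\Theta_\rho=\zeta\Theta+\pi(1-\zeta)\mathbf 1_{\{\sigma<0\}}$. Then
\[
|\Theta_\rho'|+\sin\Theta_\rho\le Ce^{-|\sigma|},\qquad
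|\Theta_\rho'+\sin\Theta_\rho|\le Ce^{-\rho}\,\mathbf 1_{\{\rho-1\le|\sigma|\le\rho\}} .
\]

Let $x_v$ be the center of $\Gamma_v$, and let $d(v)$ be the number of circles surrounding it. In the $\rho$-neighborhood of $\Gamma_v$ we put
\[
\sigma=(-1)^{d(v)}(|x-x_v|-R_v),\qquad n_3=\cos\Theta_\rho(\sigma),\qquad u=\sin\Theta_\rho(\sigma)\,\nabla\sigma .
\]
Because the signs alternate, these pieces extend by the constants $\pm\e_3$ to a smooth map, which equals $\e_3$ near infinity.

In the notation of \eqref{eq:coord}, we have $|a-s\nu|=|\Theta_\rho'+\sin\Theta_\rho|$ and $|b|=s/|x-x_v|\le2s/R_v$. This gives \eqref{eq:test1}. It also shows that $\Gamma_v$ contributes at most $C(R_v^{-1}+R_ve^{-2\rho})$ to $W$, and at most $CR_v$ to $D+A$. Now \eqref{eq:test2} follows from \eqref{eq:fact}.
\end{proof}

We enlarge $K$, if necessary, so that these maps satisfy \eqref{eq:reg} at every point.

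\subsection{The pattern of a map of low energy}

Maps in $\M$ need not be continuous, so we read off the pattern after mollifying at a fixed scale. Let $\psi_\ell$ be a standard radial mollifier supported in $B_\ell$, and write $\bar\n=\psi_\ell*\n$ and $\bar u=\psi_\ell*u$. Note that $\bar\n(x)\to\e_3$ as $|x|\to\infty$. Set $\eps_0=\min\{\eps_1,\ell^2\}$. We say that $\n$ is \emph{tame at $x$} if
\[
\|\cD\n\|_{L^2(B_1(x))}\le\eps_0 .
\]

\begin{lemma}\label{lem:moll}
There is an absolute constant $\ell\in(0,\frac12)$ with the following properties.
\begin{enumerate}
\item[(i)] If $\n$ is tame at $x$, then $|\bar\n|\ge0.99$ and $\big|\nabla\bar n_3-|\bar u|\bar u\big|\le0.01$ at $x$.
\item[(ii)] If \eqref{eq:reg} holds, then $|\n-\bar\n|+|\nabla\n-\nabla\bar\n|\le0.01$ at $x$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $\n$ is tame at $x$, then $\|\nabla\n\|_{L^2(B_\ell(x))}\le3\ell$ by \eqref{eq:small}. Poincar\'e's inequality gives
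\[
\fint_{B_\ell(x)}|\n(y)-\bar\n(x)|\,dy\le C\ell .
\]
Hence $1-|\bar\n(x)|\le C\ell$. Next we mollify \eqref{eq:third}. Since $u\mapsto|u|u$ is $2$-Lipschitz on the unit disc, we get
\[
\big|\nabla\bar n_3-|\bar u|\bar u\big|(x)\le C\ell+\frac{C\eps_0}\ell\le C\ell .
\]
The quantity in (ii) is at most $CK\ell^{1/3}$. It remains to take $\ell$ small.
\end{proof}

We fix this $\ell$, and with it $\eps_0$. By part (i), at a tame point
\begin{equation}\label{eq:transversal}
|\bar n_3|\le0.01\quad\Longrightarrow\quad|\bar u|^2\ge0.98\ \text{ and }\ |\nabla\bar n_3|\ge0.97 .
\end{equation}
Thus $\bar n_3\in\F$ whenever $\n$ is tame at every zero of $\bar n_3$. We set
\[
\eta=\frac{\eps_0^2}8,\qquad \mathcal S=\{\n\in\M\mid E[\n]<\eta\}.
\]

\begin{proposition}\label{prop:invariant}
Every $\n\in\mathcal S$ is tame at every point, and $\n\mapsto\T(\bar n_3)$ is locally constant on $\mathcal S$.
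\end{proposition}

\begin{proof}
Tameness follows from \eqref{eq:coercive}. If $\n^j\to\n$ in $\mathcal S$, then $\bar\n^j\to\bar\n$ and $\nabla\bar\n^j\to\nabla\bar\n$ uniformly on $\R^2$. In particular, the zeros of $\bar n^j_3$ stay in a fixed disc, and Lemma \ref{lem:isotopy}(ii) applies.
\end{proof}

For regular maps the mollification can be removed.

\begin{lemma}\label{lem:degree}
Let $\n\in\M$ be smooth. Suppose that, at every point, $\n$ is tame and satisfies \eqref{eq:reg}. Then $n_3\in\F$, $\T(n_3)=\T(\bar n_3)$ and $Q[\n]=q(\T(n_3))$.
\end{lemma}

\begin{proof}
Since $\n-\e_3$ is Lipschitz and square integrable, $n_3\to1$ at infinity. Let $f_t=(1-t)\bar n_3+tn_3$. At a zero of $f_t$ we have $|\bar n_3|\le0.01$ by Lemma \ref{lem:moll}(ii), and hence $|\nabla f_t|\ge0.96$ by \eqref{eq:transversal}. The first two claims follow from Lemma \ref{lem:isotopy}(i).

On $\{n_3=0\}$ we have $|u|=1$, and Lemma \ref{lem:moll} gives $|\nabla n_3-u|\le0.04$. Thus $u$ is transversal to each curve of $\{n_3=0\}$. By the theorem of turning tangents, $\oint d\varphi=2\pi$ along each of these curves, oriented counterclockwise.

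Let $\Omega_\pm=\{\pm n_3>0\}$. On $\overline{\Omega_\pm}$ consider the smooth form
\[
\alpha_\pm=(\pm1-n_3)\,d\varphi=\pm\frac{n_1dn_2-n_2dn_1}{1\pm n_3}.
\]
It satisfies $d\alpha_\pm=(\n\cdot\partial_1\n\times\partial_2\n)\,dx_1\wedge dx_2$. Since $\alpha_+$ is integrable on $\Omega_+$, its integrals over a suitable sequence of large circles tend to zero. Stokes' theorem therefore gives
\[
4\pi Q[\n]=\int_{\partial\Omega_+}d\varphi-\int_{\partial\Omega_-}d\varphi=-2\int_{\partial\Omega_-}d\varphi .
\]
As a part of $\partial\Omega_-$, the curve $v$ is oriented counterclockwise exactly when $d(v)$ is even. Hence $Q[\n]=-\sum_v(-1)^{d(v)}$.
\end{proof}

\subsection{Minimization}

The coercive term in \eqref{eq:fact} bounds the size of each wall. This yields compactness when one wall surrounds all the others.

\begin{lemma}\label{lem:diam}
Let $\Gamma$ be a compact connected subset of $\{\bar n_3=0\}$ at whose points $\n$ is tame. Then $\diam\Gamma\le CE[\n]/\delta$.
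\end{lemma}

\begin{proof}
For $x\in\Gamma$, \eqref{eq:transversal} gives $0.98\le|\bar u(x)|^2\le C\int_{B_1(x)}|u|^2dy$. By connectedness, $\Gamma$ contains at least $\frac12\diam\Gamma$ points at mutual distance at least $2$. Summing over these points, we get $\diam\Gamma\le CA[\n]$. Now use \eqref{eq:coercive}.
\end{proof}

\begin{lemma}\label{lem:compact}
Let $\n^j\in\M$ have bounded energy, and suppose that $\bar n^j_3>0$ outside a fixed disc. Then there is $\n\in\M$ such that, along a subsequence, $\n^j\to\n$ almost everywhere, $\bar\n^j\to\bar\n$ in $C^1_{\rm loc}$, and $E[\n]\le\liminf_jE[\n^j]$.
\end{lemma}

\begin{proof}
By \eqref{eq:coercive}, the energies $D[\n^j]$ and $A[\n^j]$ are bounded. At points where $\bar n^j_3>0$ we have
\[
1-n^j_3\le2|u^j|^2+8|\n^j-\bar\n^j|^2,
\]
as one sees by distinguishing the cases $n^j_3\ge-\frac12$ and $n^j_3<-\frac12$. Since $\|\n^j-\bar\n^j\|_{L^2}\le\ell\|\nabla\n^j\|_{L^2}$, it follows that $\|\n^j-\e_3\|_{L^2}^2=2Z[\n^j]$ is bounded.

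Thus a subsequence of $\n^j-\e_3$ converges weakly in $H^1$ and almost everywhere to $\n-\e_3$, with $\n\in\M$. The mollifications then converge in $C^1_{\rm loc}$, and $D$, $A$, $Z$ are lower semicontinuous.

For $y\in\Sp^2$, the quadratic form $P\mapsto\frac12|P|^2-\gamma(y_3)\,y\cdot P_1\times P_2$ on $\R^{3\times2}$ is positive definite. It therefore equals $|M(y)P|^2$ for a symmetric matrix $M(y)$ that depends continuously on $y$. We have $\cD\n^j\rightharpoonup\cD\n$ in $L^2$, and $M(\n^j)\to M(\n)$ boundedly almost everywhere. Hence $M(\n^j)\cD\n^j\rightharpoonup M(\n)\cD\n$ in $L^2$, and $W$ is lower semicontinuous as well. The claim follows from \eqref{eq:fact}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:tree}]
By Proposition \ref{prop:invariant}, the set
\[
\mathcal U_T=\{\n\in\mathcal S\mid\T(\bar n_3)=T\}
\]
is open in $\M$.

\emph{Step 1: $\inf_{\mathcal U_T}E\le\eta/2$.}
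For $v\in T$, let $N_v$ be the number of vertices of the subtree with root $v$. We assign to $v$ a disc of radius $3\rho N_v$ and the concentric circle $\Gamma_v$ of radius $R_v=3\rho N_v-\rho$. The radii of the discs assigned to the children of $v$ add up to $3\rho(N_v-1)<R_v-\rho$. These discs can therefore be placed side by side inside $\Gamma_v$, away from its $\rho$-neighborhood. Starting from the root, we obtain circles as in Lemma \ref{lem:test}, nested according to $T$.

Let $\n$ be the resulting map. It equals $\e_3$ outside a disc of radius $3\rho|T|$, and $\sum_vN_v\le|T|\hgt(T)\le|T|^2$. Choosing $\rho=L|T|$ in \eqref{eq:test2}, we obtain
\[
E[\n]\le C\Big(\frac1L+L|T|^3e^{-2L|T|}+L|T|^2\hgt(T)\,\delta+L^2|T|^4h\Big).
\]
We first take the absolute constant $L\ge2$ large, and then take $c_0\le\frac12$ small. Under \eqref{eq:range} this gives $E[\n]\le\eta/2$. By Lemma \ref{lem:degree}, $\n\in\mathcal U_T$.

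\emph{Step 2: the infimum is attained.}
Let $\n^j\in\mathcal U_T$ be a minimizing sequence. Since $T$ is a tree, one curve of $\{\bar n^j_3=0\}$ surrounds all the others. Its diameter is at most $C\eta/\delta$ by Lemma \ref{lem:diam}. After translations, $\bar n_3^j>0$ outside a fixed disc.

Lemma \ref{lem:compact} provides a limit $\n\in\M$ with $E[\n]\le\inf_{\mathcal U_T}E\le\eta/2$. In particular $\bar n_3\in\F$, and $\T(\bar n_3)=T$ by Lemma \ref{lem:isotopy}(ii). Thus $\n$ minimizes $E$ in $\mathcal U_T$.

\emph{Step 3: conclusion.}
As $\mathcal U_T$ is open, $\n$ is a local minimizer in $\M$, and so it solves \eqref{eq:EL}. By Lemma \ref{lem:reg}, it is smooth and satisfies \eqref{eq:reg} everywhere. Lemma \ref{lem:degree} gives $\T(n_3)=T$ and $Q[\n]=q(T)$.

Finally, $\T(\bar n_3)$ is constant along every continuous path in $\mathcal S$, and the pattern of $\e_3$ is empty. This proves the last assertion.
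\end{proof}

For $k\in\Z$ we now define a tree $T_k$. If $k\ge0$, it consists of a root with $k+1$ children. If $k<0$, it consists of a root with one child, which in turn has $|k|$ children. In both cases
\[
q(T_k)=k,\qquad |T_k|\le|k|+2,\qquad \hgt(T_k)\le3 .
\]

\begin{proof}[Proof of Corollary \ref{cor:degree}]
For (i), apply Theorem \ref{thm:tree} to $T_k$.

For (ii), let $m\ge\max\{1,|k|\}$. Start from a path $v_0,\dots,v_{2m+1}$ rooted at $v_0$, for which $q=0$. Attach $k$ leaves to $v_0$ if $k\ge0$, and $|k|$ leaves to $v_1$ if $k<0$. Given a nonempty set $S\subset\{1,\dots,m\}$, attach in addition one leaf to each of $v_{2j}$ and $v_{2j+1}$ for every $j\in S$.

The resulting tree has $q=k$ and at most $7m$ vertices. For $1\le j\le m$, it has two vertices with $d(v)=2j+1$ if $j\in S$, and only one otherwise. So we obtain $2^m-1$ different trees. None of them is a path, whereas the walls of an axisymmetric map are concentric circles. Theorem \ref{thm:tree} applies to all these trees if $(7m)^3\delta\le c_0$. The claim follows by taking the largest such $m$.
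\end{proof}

\section{All degrees at a fixed coupling}\label{sec:all}

Throughout this section $h=0$. When $|k|$ is large compared with $\delta^{-1/2}$, our test maps no longer have small total energy. We recover smallness locally by imposing a symmetry. Let $N$ be the number of leaves of $T_k$. Let $\rot$ be the rotation of $\R^2$ by $2\pi/N$, and $\hat\rot$ the corresponding rotation of $\R^3$ about $\e_3$. We set
\[
\M^N=\{\n\in\M\mid\n(\rot x)=\hat\rot\,\n(x)\}.
\]
The energy is invariant under this action. For $\n\in\M^N$, the functions $|\cD\n|$ and $\bar n_3$ are $\rot$-invariant.

\begin{proposition}\label{prop:sym}
There is an absolute constant $\delta_0\in(0,\delta_1]$ such that, if $\delta\le\delta_0$ and $|k|>c_1\delta^{-1/2}$, then $E$ has a smooth critical point $\n\in\M^N$ with $\T(n_3)=T_k$ and $Q[\n]=k$. It is a local minimizer in $\M^N$.
\end{proposition}

The proof uses the rigidity of the equation $\cD\n=0$.

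\begin{lemma}\label{lem:rigid}
There is an absolute constant $\eps_2\in(0,\eps_0]$ such that $\|\cD\n\|_{L^2(B_{60}(x))}\le\eps_2$ implies the following.
\begin{enumerate}
\item[(i)] If $\bar n_3(x)=0$, then $\{\bar n_3=0\}\cap B_{50}(x)$ is connected.
\item[(ii)] If $\bar n_3$ has no zero in $B_{50}(x)$, then $|\bar u(x)|\le\frac1{20}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that one of the assertions fails, with $x=0$, along a sequence satisfying $\|\cD\n^j\|_{L^2(B_{60})}\to0$. By \eqref{eq:small}, a subsequence converges weakly in $H^1(B_{60})$ to a map $\n$ with $\nabla\n=\Xi(\n)$. This map is Lipschitz, and hence $C^1$. Moreover, $\bar\n^j\to\bar\n$ in $C^1(\overline{B_{55}})$.

On a component of $\{u\ne0\}$, \eqref{eq:coord} shows that $\nu$ is constant and that $n_3(y)=\tanh(\nu\cdot y+\beta)$ for some $\beta\in\R$. This function stays away from $\pm1$ on $B_{60}$, so the component is the whole disc. Thus either $\n\equiv\pm\e_3$, or $\bar n_3(y)=G(\nu\cdot y+\beta)$ with $G$ odd and $G'>0$.

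In case (i) the second alternative holds with $\beta=0$. By the implicit function theorem, the zero sets of $\bar n_3^j$ are graphs converging in $C^1$ to a diameter. For large $j$ they meet $B_{50}$ in a single arc, which is a contradiction.

In case (ii), either $\n$ is constant or $|\beta|\ge50$. Then $|\bar u(0)|\le1/\cosh49$, which is again a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:sym}]
Since $N\ge|k|>c_1\delta^{-1/2}$, we have $\delta^{-1}\le CN^2$. By decreasing $\delta_0$, we may also assume that $N$ exceeds any given absolute constant.

\emph{Step 1: a constrained minimizer.}
If $|y|\ge N$, the $N$ rotated copies of $B_1(y)$ are disjoint. Hence \eqref{eq:coercive} gives $\int_{B_1(y)}|\cD\n|^2dx\le8E[\n]/N$ for $\n\in\M^N$. Covering by unit discs, we find an absolute constant $\eta_1>0$ such that, for $\n\in\M^N$,
\begin{equation}\label{eq:far}
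E[\n]<N\eta_1\quad\Longrightarrow\quad\|\cD\n\|_{L^2(B_{60}(x))}\le\eps_2\ \text{ for all }|x|\ge2N .
\end{equation}
We define
\[
\mathcal K=\Big\{\n\in\M^N\ \Big|\ E[\n]<N\eta_1,\ \ |\bar n_3|\ge\tfrac12\text{ on }\overline{B_{2N}},\ \ \T(\bar n_3)=T_k\Big\}.
\]
The first two conditions imply that $\n$ is tame at every zero of $\bar n_3$, so the third one makes sense.

To see that $\mathcal K$ is nonempty, take $N$ circles of radius $2\rho$ whose centers are equally spaced on $\partial B_{2N\rho}$. Add the circle $\partial B_{(2N+5)\rho}$ and, if $k<0$, also $\partial B_{(2N+8)\rho}$. The map constructed in Lemma \ref{lem:test} belongs to $\M^N$ and is constant on $B_{2N+1}$. Its energy is at most
\[
CN\big(\rho^{-1}+\rho e^{-2\rho}+\delta\rho\big).
\]
We fix a large absolute $\rho$, and then take $\delta_0$ small. This makes the energy less than $N\eta_1$, and by \eqref{eq:test1} the map is tame everywhere. By Lemma \ref{lem:degree} it lies in $\mathcal K$.

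For a map in $\mathcal K$, the outermost curve of $\{\bar n_3=0\}$ is $\rot$-invariant, so its convex hull contains the origin. By Lemma \ref{lem:diam}, it lies in a disc centered at the origin that is independent of the map. Lemmas \ref{lem:compact} and \ref{lem:isotopy}(ii) now show that $E$ attains its infimum over $\mathcal K$ at some $\n$. It remains to prove that the constraint on $\overline{B_{2N}}$ is inactive.

\emph{Step 2: $\bar n_3$ has no zero in $B_{5N}$.}
We first observe that no leaf curve is $\rot$-invariant. By Brouwer's theorem, a curve of $\{\bar n_3=0\}$ that is invariant under a nontrivial rotation surrounds the origin. At most one leaf can do so. If one leaf were $\rot$-invariant, the cyclic group of order $N$ would therefore act freely on the other $N-1$ leaves, which is impossible.

Now let $x$ be a zero with $|x|\le6N$, and let $\Gamma$ be the curve through $x$. Then $|x|>2N$ and $|\rot x-x|\le12\pi<50$. By \eqref{eq:far} and Lemma \ref{lem:rigid}(i), the set $I=\{\bar n_3=0\}\cap B_{50}(x)$ is an open arc of $\Gamma$, and it contains both $x$ and $\rot x$. Hence $\rot\Gamma=\Gamma$.

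The set $\bigcup_j\rot^jI$ is open in $\Gamma$, connected and $\rot$-invariant. If it were not all of $\Gamma$, its complement would be an invariant closed arc or point. It would then contain a fixed point of $\rot$, although $0\notin\Gamma$. We conclude that
\begin{equation}\label{eq:circular}
\rot\Gamma=\Gamma,\qquad\Gamma\subset B_{|x|+50}.
\end{equation}

Suppose that $|x|\le5N$. By \eqref{eq:circular}, $\Gamma$ is not a leaf, so it surrounds a leaf, and this leaf lies in $B_{5N+50}\subset B_{6N}$. Applying \eqref{eq:circular} to that leaf, we find that it is invariant. This is a contradiction.

\emph{Step 3: exponential decay.}
Small equivariant variations supported in $\{|x|>2N+1\}$ remain in $\mathcal K$. The first variation of $E$ at $\n$ does not change when a test field is averaged over the rotation group. Hence $\n$ solves \eqref{eq:EL} in this region. By \eqref{eq:far} and Lemma \ref{lem:reg}, estimate \eqref{eq:reg} holds for $|x|\ge2N+2$.

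Let $\mathcal A=\{2N+2\le|x|\le4N\}$. Step 2, Lemma \ref{lem:rigid}(ii) and Lemma \ref{lem:moll}(ii) give $|u|\le\frac1{10}$ on $\mathcal A$. In particular, $n_3$ has a constant sign on $\mathcal A$, and $|n_3|\ge0.99$ there. By \eqref{eq:curl}, the third component of \eqref{eq:EL} reads
\[
-\Delta n_3=n_3\big(|\nabla\n|^2+|u|^2\big)-2r\big(|u|^2\dv u+n_3\,u\cdot\nabla n_3\big).
\]
Since $|\nabla n_3|\le|u||\nabla\n|$ and $2r\le4/\pi$, the last term is bounded in modulus by
\[
4|u|^2|\nabla\n|\le\tfrac15\big(|\nabla\n|^2+|u|^2\big).
\]
Therefore $g=1-|n_3|$ satisfies
\begin{equation}\label{eq:sub}
\Delta g\ge\frac12\big(|\nabla\n|^2+|u|^2\big)\ge\frac12g\qquad\text{on }\mathcal A .
\end{equation}

Let $3N-1\le|x|\le3N+2$. The square of side $N$ centered at $x$ lies in $\mathcal A$. On this square we compare $g(x+y)$ with
\[
\frac{\cosh(y_1/\sqrt2)+\cosh(y_2/\sqrt2)}{\cosh(N/\sqrt8)},
\]
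which gives equality in $\Delta g\ge\frac12g$ and is at least $1$ on the boundary. The maximum principle yields $g(x)\le4e^{-N/3}$. Testing \eqref{eq:sub} with a radial cut-off function, we obtain
\begin{equation}\label{eq:annulus}
\int_{B_{3N+1}\setminus B_{3N}}\big(|\nabla\n|^2+|u|^2\big)dx\le CNe^{-N/3}.
\end{equation}

\emph{Step 4: the constraint is inactive.}
Let $\chi$ be a radial cut-off function, equal to $0$ on $B_{3N}$ and to $1$ outside $B_{3N+1}$, with $|\nabla\chi|\le C$. We define $\mathbf m=\n$ outside $B_{3N+1}$, and
\[
\mathbf m=\Big(\chi n_1,\ \chi n_2,\ \pm\sqrt{1-\chi^2|u|^2}\Big)\qquad\text{in }B_{3N+1},
\]
where the sign is that of $n_3$ on $\mathcal A$. Then $\mathbf m\in\M^N$, and $|\bar m_3|\ge0.99$ on $B_{3N+2}$. By Step 2, the functions $\bar m_3$ and $\bar n_3$ have the same zeros, and they agree near these zeros. If $E[\mathbf m]<E[\n]$, then $\mathbf m$ would belong to $\mathcal K$, contradicting minimality. Hence $E[\n]\le E[\mathbf m]$.

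We express both energies by \eqref{eq:fact}, whose density is nonnegative. For $\mathbf m$ this density vanishes on $B_{3N}$, and on $B_{3N+1}\setminus B_{3N}$ it is at most $C(|\nabla\n|^2+|u|^2)$. So \eqref{eq:annulus} implies
\[
\int_{B_{3N}}\big(|\cD\n|^2+\delta|u|^2\big)dx\le CNe^{-N/3}.
\]
Recall that $\delta^{-1}\le CN^2$. For large $N$, it follows that $\n$ is tame at every point of $\overline{B_{2N}}$, and that $|\bar u|\le\frac1{10}$ there. Lemma \ref{lem:moll}(i) then gives $|\bar n_3|>\frac9{10}$ on $\overline{B_{2N}}$.

Thus $\n$ is an interior point of $\mathcal K$ in $\M^N$, and hence a local minimizer in $\M^N$. Averaging test fields as in Step 3, we see that it solves \eqref{eq:EL} on all of $\R^2$. Since $\n$ is tame everywhere, Lemmas \ref{lem:reg} and \ref{lem:degree} show that it is smooth, that $\T(n_3)=T_k$, and that $Q[\n]=k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:all}]
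Use Corollary \ref{cor:degree}(i) when $|k|\le c_1\delta^{-1/2}$, and Proposition \ref{prop:sym} otherwise.
\end{proof}

\end{document}
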